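# The Muskat problem with wall contact: well-posedness and finite-time breakdown for all viscosities and dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two fluids in a porous slab whose interface may touch the impermeable walls. For such interfaces, a theory of regular solutions has been available only in the plane and for equal viscosities, where there is an explicit contour equation. We prove local well-posedness for smooth periodic data in every dimension and for every viscosity ratio, including the one-phase problem. Only the Rayleigh–Taylor condition is assumed, and the contact set is arbitrary. The main tool is a calculus for the Dirichlet-to-Neumann operator of a layer of vanishing thickness. We then derive a monotonicity formula at contact points. It shows that every nontrivial one-phase solution with a dry point blows up, and that for every viscosity ratio there are arbitrarily small data whose solutions break down in finite time.

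## 1. Introduction

When two immiscible fluids share a porous medium, the heavier one tends to spread underneath the lighter one. The standard model for this process is the Muskat problem. Its analysis rests on the fact that the interface solves a nonlocal parabolic equation of order one, provided that a sign condition holds and both layers have positive thickness. The second proviso fails in basic situations, for instance when salt water advances along the bed of an aquifer, or when a groundwater mound is surrounded by dry rock.

We remove this proviso for smooth interfaces between flat walls. The difficulty is that the thickness of a layer is also the range of the nonlocal interactions it transmits. Near the contact set, the equation therefore loses its parabolicity and changes its order at the same time.

### 1.1. From separated to touching interfaces

Let $d\ge1$, $L>0$, $\mathbb T=\mathbb R^d/L\mathbb Z^d$ and
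$$\mathcal H=\{h\in C^\infty(\mathbb T):0\le h\le1\}.$$
A function $h\in\mathcal H$ divides the slab $\mathbb T\times(0,1)$ into the layers $\Omega_-=\{0<y<h(x)\}$ and $\Omega_+=\{h(x)<y<1\}$. The velocity $v$ and the pressure $p$ obey Darcy's law,
$$\mu_\pm v=-\nabla_{x,y}(p+\rho_\pm y),\qquad \operatorname{div}_{x,y}v=0\qquad\text{in }\Omega_\pm .$$
The pressure is continuous, the interface moves with both fluids, and there is no flow through the walls. We normalize the densities to $\rho_-=1$, $\rho_+=0$, and allow all viscosities $\mu_->0$, $\mu_+\ge0$. The case $\mu_+=0$ is the one-phase problem, in which $p=0$ in $\Omega_+$. The upper wall then plays no role, and $h\le1$ can be arranged by scaling.

For $h>0$, the Dirichlet-to-Neumann operator is $G(h)\psi=(\partial_y\Phi-\nabla h\cdot\nabla\Phi)|_{y=h}$. Here $\Phi$ is harmonic in $\Omega_-$, equals $\psi$ on the interface, and satisfies $\partial_y\Phi=0$ on the bottom. As in [NP], the Muskat problem takes the form
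$$\partial_th=\mathcal N(h):=-G(h)\psi_-,\qquad \mu_-\psi_--\mu_+\psi_+=h,\qquad G(h)\psi_-+G(1-h)\psi_+=0, \tag{1.1}$$
where the last equation is dropped if $\mu_+=0$. The Rayleigh–Taylor condition requires the jump of $\partial_yp$ across the interface to be positive, that is,
$$a(h):=\frac{1+(\mu_--\mu_+)\mathcal N(h)}{1+|\nabla h|^2}>0. \tag{1.2}$$

For constant $h$, the symbol of $G(h)$ is $|\xi|\tanh(h|\xi|)$. So $G(h)$ resembles $(-\Delta)^{1/2}$ where the layer is thick, and the local operator $-\operatorname{div}(h\nabla\,\cdot\,)$ near the zeros of $h$. These zeros can form any closed set.

### 1.2. Background on the Muskat problem

Away from the walls, the local theory is well developed. With a viscosity jump, see [CCG] for the plane and [NP, MP] for all subcritical Sobolev spaces $H^s$ in any dimension. Known mechanisms of breakdown include overturning [CCFGL] and splashes [CCFG]. Nguyen and Pausader [NP] allow rough walls at a positive distance from the interface. They list the case where the two meet among the difficult problems that they leave open.

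The closest work to ours is that of Zlatoš, for $d=1$ and $\mu_-=\mu_+$. In [Z1] he proves local well-posedness for touching $H^3$ interfaces on the half-plane and on strips. He also explains why tangential contact is the natural regime there. In [Z2] he shows that, on the half-plane, nontrivial periodic touching data with slope at most $3/10$ develop a singularity while the slope stays bounded. Both papers work with the explicit contour equation, and the second relies on a maximum principle for the slope. With a viscosity jump, the velocity is given only implicitly, by a transmission problem in cusped domains.

Contact with vertical side walls, in the presence of surface tension, is treated in [BCG]. For static transmission problems, estimates independent of the distance between interfaces were obtained in [LV, DX]. To our knowledge, regular solutions touching the bottom have not been constructed before for unequal viscosities or for the one-phase problem, in any dimension.

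### 1.3. Main results: The Dirichlet-to-Neumann operator of a vanishing layer

We extend $G(h)$ to all $h\in\mathcal H$ and establish the following properties, with constants independent of $\min h$.

*(a) Uniform regularity.* The operator $G(h)$ maps $H^s$ to $H^{s-1}$ for all $s\in\mathbb R$.

*(b) Commutators and parametrices.* Commutators with $G(h)$ are of lower order, when measured in the dual of the degenerate energy norm. Where the layer is thick, $G(h)$ has a classical parametrix.

*(c) Linearization.* The usual shape-derivative formula holds for derivatives of any order and for differences, with remainders in the same dual norm.

One technique is taken from Kreisbeck and Schönberger [KS]. They treat a nonlocal gradient whose interaction range $\delta(x)$ vanishes outside a domain as a single operator on the whole space. They obtain lower-order commutators by bounding the derivatives of $\delta$ by powers of $\delta$. We use this device with $\delta=h$. Their results require $\delta$ to vanish to infinite order, so we prove the estimates directly, using energy arguments in the manner of Friedrichs [F]. In (c) we use Alinhac's good unknown [A], as is customary for water waves [L].

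### 1.4. Main results: Well-posedness and breakdown

With these tools we prove the following in every dimension.

*(d) Local well-posedness (Theorem 5.1).* For all viscosities, every $h_0\in\mathcal H$ satisfying (1.2) generates a unique smooth solution. Condition (1.2) is automatic for small data, for one phase, and for equal viscosities.

*(e) Blow-up for one phase (Theorem 5.4(i)).* Every solution that has a dry point and is not identically zero loses regularity in finite time.

*(f) Breakdown for all viscosities (Theorem 5.4(ii)).* If $h_0$ is even and has a nondegenerate zero at the origin, then the solution in (d) has finite lifespan.

Neither (e) nor (f) restricts the slope. Both come from one identity, which in case (f) reads
$$\frac{d}{dt}\Big(\frac{\mu_-}{d+2}\log\det\nabla^2h(0,t)+(\mu_--\mu_+)\mathcal M\Big)=\Delta h(0,t)+\mathcal D,\qquad \mathcal D\ge\tfrac32\mathcal M^2.$$
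Here $\mathcal M\ge0$ is a singular harmonic moment of the interface. Harmonic moments go back to Richardson [R]; see also [Ho] for the two-phase problem.

We do not treat positive contact angles, and we do not optimize the Sobolev index that controls the lifespan. In (f), for $0<\mu_+\ne\mu_-$, we do not decide whether a norm blows up or (1.2) degenerates first. In the planar case with equal viscosities, the results of [Z1, Z2] are finer in these respects.

### 1.5. Structure of the manuscript

Section 2 fixes notation and records commutator estimates. Section 3 proves (a)–(c). Section 4 couples the two layers and derives the energy inequalities. Section 5 contains the results on existence and breakdown.

## 2. Preliminaries

### 2.1. General notation and terminology

Let $S=\mathbb T\times[0,1]$, with coordinates $(x,z)$. We write $f|_0$ and $f|_1$ for the restrictions to $z=0$ and $z=1$. The operators $\nabla$, $\operatorname{div}$, $\Delta$ and $\partial^\alpha$ act in $x$ only. The symbol $\|\cdot\|_s$ denotes the norm of $H^s(\mathbb T)$ or of $L^2(0,1;H^s(\mathbb T))$, and $\|\cdot\|=\|\cdot\|_0$. The $L^2$ product is $\langle\cdot,\cdot\rangle$. We fix $m=d+6$.

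A constant $C$ may depend on $d$, $L$, $\mu_\pm$, on the Sobolev indices in the estimate, and on an upper bound for $\|h\|_n$. Here $n$ depends only on $d$ and on those indices. We call an estimate *tame* if $n$ depends on $d$ alone. **No constant depends on the distance of the interface from the walls.**

Taylor's formula gives Glaeser's inequality [G],
$$|\nabla h|^2\le2\|\nabla^2h\|_{L^\infty}\,h\qquad\text{for }h\in\mathcal H. \tag{2.1}$$
We also use Moser's inequality [T, Ch. 13, §3]: if $|\alpha|+|\beta|=k$, then
$$\|\partial^\alpha f\,\partial^\beta g\|\le c\,\big(\|f\|_{L^\infty}\|g\|_k+\|g\|_{L^\infty}\|f\|_k\big). \tag{2.2}$$

### 2.2. Multipliers and pseudo-differential operators

Set $\operatorname{Op}(\sigma)f=\sum_\xi\sigma(x,\xi)\hat f(\xi)e^{ix\cdot\xi}$. All our symbols satisfy $\sigma(x,-\xi)=\overline{\sigma(x,\xi)}$, so real functions are mapped to real functions. For the classes $S^s_{1,0}$ we use Sobolev boundedness and the standard expansions of compositions and adjoints [H, §18.1]. The resulting constants depend on finitely many seminorms of the symbols.

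For $N\ge1$, let $\Lambda_N$ have the symbol $\langle\xi\rangle_N=(N^2+|\xi|^2)^{1/2}$, and put $\Lambda=\Lambda_1$. A *multiplier of order $s$* has a symbol $\sigma(\xi)$ with $|\partial^\alpha\sigma|\le c_\alpha\langle\xi\rangle_N^{s-|\alpha|}$, uniformly in $N$.

**Lemma 2.1 (Commutator expansion).** *Let $P$ be a multiplier of order $s$, or let $P=\operatorname{Op}(\sigma)$ with $\sigma\in S^0_{1,0}$, $s=0$ and $N=1$. Then $[P,h]=\nabla h\cdot P'+P''$, where*
$$\|P'f\|+\|P''f\|_1+\|[P,\nabla h]f\|\le C\|\Lambda_N^{s-1}f\|.$$
*If $P$ is a multiplier, then $P'$ is a vector of multipliers of order $s-1$. If moreover $s\ge2$, the left-hand side also has the tame bound $C(\|\Lambda_N^{s-1}f\|+\|h\|_{s+1}\|f\|_m)$. The constants are independent of $N$.*

*Proof.* The case $\sigma\in S^0_{1,0}$ follows from the composition formula. For a multiplier, let $P'$ have the symbol $-i\nabla\sigma$. Write $\zeta$ and $\eta$ for the frequencies of $h$ and $f$. We have to bound
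$$\langle\eta+\zeta\rangle_1\,|\sigma(\eta+\zeta)-\sigma(\eta)-\zeta\cdot\nabla\sigma(\eta)|+|\zeta|\,|\sigma(\eta+\zeta)-\sigma(\eta)|.$$
By Taylor's formula and Peetre's inequality, this is at most $c\langle\zeta\rangle_1^{|s|+5}\langle\eta\rangle_N^{s-1}$. For $s\ge2$ it is also at most $c(|\zeta|^2\langle\eta\rangle_N^{s-1}+|\zeta|^{s+1})$. Since $m>d/2+5$, Young's convolution inequality gives both claims. ∎

## 3. The Dirichlet-to-Neumann operator of a vanishing layer

### 3.1. Definition and first properties

Let $h\in\mathcal H$. For $U=(u,w)\in C^\infty(S;\mathbb R^d\times\mathbb R)$, put $\theta=-\int_z^1w\,dz'$ and $j=\int_0^zu\,dz'$, and define
$$\mathcal L_hU=\big(u+zw\nabla h-\nabla(h\theta),\ \ w-z\,u\cdot\nabla h+\operatorname{div}(hj)\big).$$
If $h>0$ and $\Phi$ is as in Section 1.1, the chain rule shows that $U=(\nabla_{x,y}\Phi)(x,zh(x))$ solves
$$\mathcal L_hU=(\nabla\psi,0). \tag{3.1}$$
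Indeed, $\Phi(x,zh)=\psi+h\theta$ gives the first component. The second is Laplace's equation integrated from the bottom. The system (3.1) involves no division by $h$.

We also need approximate solutions. A *triple* $(\phi,J,U)$ consists of smooth functions on $S$ with values in $\mathbb R$, $\mathbb R^d$ and $\mathbb R^{d+1}$, such that $J|_0=0$. Its *residuals* are
$$e_1=\nabla\phi-u-zw\nabla h,\qquad e_2=-\operatorname{div}J-w+z\,u\cdot\nabla h,\qquad e_3=\partial_z\phi-hw,\qquad e_4=\partial_zJ-hu.$$
We measure them by
$$\mathcal E=\|e_1\|+\|e_2\|+\|e_3\|_Y+\|e_4\|_Y,\qquad \|e\|_Y:=\inf\big\{\|f\|+\|g\|_1:e=\sqrt h\,f+g\big\}.$$
Note that $\|e\|\le\|e\|_Y$, and that $\|\nabla h\cdot f\|_Y\le C\|f\|$ by (2.1).

**Lemma 3.1 (Green's formula with residuals).** *Any two triples satisfy*
$$\big|\langle\phi|_1,\operatorname{div}\tilde J|_1\rangle+\langle hU,\tilde U\rangle\big|\le C\mathcal E\big(\|\sqrt h\,\tilde U\|+\tilde{\mathcal E}\big)+C\tilde{\mathcal E}\big(\|\sqrt h\,U\|+\mathcal E+\|\phi|_1\|\big).$$
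*In particular, $\|\sqrt h\,U\|\le C\mathcal E$ whenever $\phi|_1=0$.*

*Proof.* Integrating by parts and inserting the residuals gives
$$
\begin{aligned}
-\langle\phi|_1,\operatorname{div}\tilde J|_1\rangle&=\int_S\nabla\phi\cdot\partial_z\tilde J-\partial_z\phi\operatorname{div}\tilde J\\
&=\int_S hU\cdot\tilde U+h\tilde u\cdot e_1+hw\tilde e_2-e_3\operatorname{div}\tilde J+\tilde e_4\cdot\nabla\phi .
\end{aligned}
$$
Write each of $e_3$ and $\tilde e_4$ as $\sqrt h f+g$, and integrate by parts in the terms with $g$. The estimate then follows from
$$\|\sqrt h\,\nabla\phi\|+\|\sqrt h\operatorname{div}J\|+\|\phi-\phi|_1\|+\|J\|\le C\big(\|\sqrt h\,U\|+\mathcal E\big),$$
which holds for every triple by the definition of the residuals. For the last claim, take the two triples equal. ∎

The next result removes the weight $\sqrt h$.

**Proposition 3.2 (Uniform estimates).** *Let $U$ be smooth and $F=\mathcal L_hU$. Then $\|U\|_s\le C\|F\|_s$ for all $s\in\mathbb R$. For $s\ge2$ one also has the tame estimate*
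$$\|U\|_s\le C\big(\|F\|_s+\|h\|_{s+1}\|F\|_m\big).$$

*Proof.* Put $Q=\|\Lambda_N^sF\|+\|\Lambda_N^{s-1}U\|$. For the tame estimate, add $\|h\|_{s+1}\|U\|_m$ to $Q$ and use the tame bound of Lemma 2.1 throughout.

*Step 1.* Let $P$ be a multiplier of order $s$. The triple $(P(h\theta),P(hj),PU)$ has the residuals
$$e_1=-PF_1+z[P,\nabla h]w,\quad e_2=-PF_2-z[P,\nabla h]\cdot u,\quad e_3=[P,h]w,\quad e_4=[P,h]u, \tag{3.2}$$
where $F=(F_1,F_2)$. Thus $\mathcal E\le CQ$ by Lemma 2.1. Since $\theta|_1=0$, Lemma 3.1 and (2.1) give
$$\big\||\nabla h|\,PU\big\|\le C\|\sqrt h\,PU\|\le CQ. \tag{3.3}$$

*Step 2.* We can write
$$\mathcal L_hU=U-h\,\mathcal SU-\sum_i\partial_ih\,\mathcal T_iU,\qquad \mathcal SU=(\nabla\theta,-\operatorname{div}j)=\sum_i\mathcal S_i\partial_iU.$$
Here $\mathcal S_i$ and $\mathcal T_i$ are fixed bounded operators on $L^2(0,1)^{d+1}$. The operator $\mathcal S$ is skew-symmetric, because $\langle\mathcal SU,U\rangle=\int_S\partial_z(j\cdot\nabla\theta)=0$.

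Let $P=\Lambda_N^s$. Skew-symmetry and (3.3) yield
$$2|\langle h\mathcal SPU,PU\rangle|=\Big|\sum_i\langle\partial_ih\,\mathcal S_iPU,PU\rangle\Big|\le CQ\|PU\|.$$
Moreover,
$$PU-h\mathcal SPU=PF+\sum_i\mathcal T_iP(\partial_ih\,U)+\sum_i\mathcal S_i[P,h]\partial_iU, \tag{3.4}$$
where
$$[P,h]\partial_iU=\nabla h\cdot\partial_iP'U+\nabla\partial_ih\cdot P'U+\partial_iP''U-[P,\partial_ih]U.$$
The components of $\partial_iP'$ are multipliers of order $s$. By (3.3) and Lemma 2.1, the right-hand side of (3.4) therefore has norm at most $CQ$. Testing (3.4) with $PU$ gives $\|\Lambda_N^sU\|\le CQ$.

Since $\|\Lambda_N^{s-1}U\|\le N^{-1}\|\Lambda_N^sU\|$, this term of $Q$ is absorbed once $N\ge2C$. This proves the first estimate. In the tame case we use the first estimate, with $s=m$, to bound $\|U\|_m$. ∎

**Corollary 3.3 (Solvability).** *For $h\in\mathcal H$ and $\psi\in C^\infty(\mathbb T)$, equation (3.1) has a unique smooth solution. It satisfies*
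$$w|_0=0,\qquad \partial_zU=h\,\mathcal B(z\nabla h)\nabla U, \tag{3.5}$$
*with a fixed smooth matrix function $\mathcal B$. For two pairs of data and $s\ge m$,*
$$\|U_1-U_2\|_s\le C\big(\|\psi_1-\psi_2\|_{s+1}+\|h_1-h_2\|_{s+1}\|\psi_2\|_{s+2}\big). \tag{3.6}$$

*Proof.* Uniqueness and (3.6) follow from Proposition 3.2, since $\mathcal L_h$ is affine in $h$. Setting $z=0$ in (3.1) gives $w|_0=0$. Differentiating (3.1) in $z$ gives
$$\partial_zu+z\,\partial_zw\,\nabla h=h\nabla w,\qquad \partial_zw-z\nabla h\cdot\partial_zu=-h\operatorname{div}u.$$
The matrix on the left is the identity plus a skew matrix, which proves (3.5).

For $h^\varepsilon=\varepsilon+(1-2\varepsilon)h$, a smooth solution exists by classical elliptic theory. Proposition 3.2 and (3.5) bound all its derivatives uniformly in $\varepsilon$. A subsequence therefore converges to a solution for $h$. ∎

**Definition 3.4 (Dirichlet-to-Neumann operator).** With $U$ as in Corollary 3.3, set
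$$\phi=\psi+h\theta,\qquad J=hj,\qquad \bar u=j|_1,\qquad (V,B)=U|_1,\qquad G(h)\psi=-\operatorname{div}(h\bar u).$$
We call $(\phi,J,U)$ the *exact triple* of $\psi$. Its residuals vanish.

We abbreviate $G=G(h)$. Evaluating (3.1) at $z=1$ gives
$$V=\nabla\psi-B\nabla h,\qquad (1+|\nabla h|^2)B=G\psi+\nabla h\cdot\nabla\psi. \tag{3.7}$$
So the definition agrees with the classical one when $h>0$. At a zero of $h$ we have $\nabla h=0$, and (3.1) reduces to $U=(\nabla\psi,0)$.

By Lemma 3.1, $G$ is symmetric and $|\psi|_h^2:=\langle G\psi,\psi\rangle=\|\sqrt h\,U\|^2$. We introduce the energy norm and its dual,
$$\|\psi\|_X=\|\psi\|+|\psi|_h,\qquad \|f\|_{X'}=\sup\{\langle f,\chi\rangle:\chi\in C^\infty(\mathbb T),\ \|\chi\|_X\le1\}.$$

**Lemma 3.5 (Traces and approximate solutions).**

*(i) One has $|\psi|_h\le C\|\psi\|_{1/2}$. Hence $\|f\|_{-1/2}\le C\|f\|_{X'}$ and $\|G\psi\|_{X'}\le C\|\psi\|_{1/2}$.*

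*(ii) If $\psi$ has mean zero, then $\|\psi\|_{1/2}\le C(|\psi|_h+|\psi|_{1-h})$.*

*(iii) Every triple satisfies $\|\operatorname{div}J|_1+G(\phi|_1)\|_{X'}\le C\mathcal E$.*

*Proof.* By (3.6), we may assume $0<h<1$ in (i) and (ii). Then $|\psi|_h^2$ is the least Dirichlet integral over $\Omega_-$ among all extensions of $\psi$. For (i), use the competitor $\Psi(x,y-h(x))$, where $\Psi$ is the bounded harmonic extension of $\psi$ to $\{y<0\}$.

For (ii), glue the minimizers in $\Omega_-$ and $\Omega_+$, and reflect evenly across $y=1$. Compose the result with $(x,z)\mapsto(x,h(x)+z)$ and apply the trace inequality on $S$.

For (iii), apply Lemma 3.1 to the given triple and the exact triple of $\chi$, in both orders, and subtract. ∎

### 3.2. Commutators and a local parametrix

**Lemma 3.6 (Commutators).** *Let $P$ be as in Lemma 2.1, with $N=1$. Then*
$$\|[P,G]\psi\|_{X'}\le C\|\psi\|_s. \tag{3.8}$$
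*Consequently, $\|G\psi\|_{s-1}\le C\|\psi\|_s$ for all $s\in\mathbb R$. If $R$ has a purely imaginary symbol in $S^0_{1,0}$, then*
$$|\langle G\psi,R\psi\rangle|\le C\|\psi\|\,\|\psi\|_X. \tag{3.9}$$

*Proof.* Apply $P$ to the exact triple of $\psi$. The residuals are those in (3.2) with $F=0$. Hence $\mathcal E\le C\|U\|_{s-1}\le C\|\psi\|_s$, and Lemma 3.5(iii) gives (3.8).

The mapping property follows from Lemma 3.5(i) on taking $P=\Lambda^{s-1/2}$. Finally,
$$2\langle G\psi,R\psi\rangle=\langle[G,R]\psi,\psi\rangle+\langle G\psi,(R+R^*)\psi\rangle .$$
Since $R+R^*$ has order $-1$, the last term is at most $C|\psi|_h\|\psi\|$ in absolute value. ∎

**Lemma 3.7 (Parametrix where the layer is thick).** *Let $W$ be a smooth vector field supported in $\{h\ge1/3\}$. Then there is an operator $R$ with purely imaginary symbol in $S^0_{1,0}$ such that*
$$\|GRf-W\cdot\nabla f\|_{X'}\le C\|f\|.$$
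*The constant and each seminorm of the symbol are controlled by finitely many derivatives of $h$ and $W$.*

*Proof.* Define
$$\lambda=\sqrt{(1+|\nabla h|^2)|\xi|^2-(\nabla h\cdot\xi)^2},\qquad \beta=\frac{\lambda+i\nabla h\cdot\xi}{1+|\nabla h|^2},\qquad \eta=i\xi-\beta\nabla h .$$
A direct computation gives
$$\beta-\eta\cdot\nabla h=\lambda=-i\xi\cdot\eta/\beta. \tag{3.10}$$
Let $\sigma=iW\cdot\xi/\lambda$, cut off evenly near $\xi=0$. Put $R=\operatorname{Op}(\sigma)$ and $\sigma_z=ze^{(z-1)h\beta}\sigma$. On the support of $W$ we have $\operatorname{Re}(h\beta)\ge|\xi|/C$. Hence $\sigma_z$ is bounded in $S^0_{1,0}$ and $(1-z)\sigma_z$ is bounded in $S^{-1}_{1,0}$, uniformly in $z\in[0,1]$.

Consider the triple
$$\phi=\operatorname{Op}(\sigma_z)f,\qquad J=\operatorname{Op}(\beta^{-1}\eta\,\sigma_z)f,\qquad u=\operatorname{Op}(\eta\,\sigma_z)f,\qquad w=\operatorname{Op}(\beta\sigma_z)f.$$
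In $e_3$ and $e_4$, the terms of first order cancel. In $e_1$ and $e_2$ they carry a factor $1-z$, by the definition of $\eta$ and by (3.10). So all residuals result from applying operators of order zero to $f$. They vanish where $h<1/3$, and therefore $\mathcal E\le C\|f\|$.

Finally, $\phi|_1=Rf$, and $\|\operatorname{div}J|_1+W\cdot\nabla f\|\le C\|f\|$ by (3.10). Lemma 3.5(iii) completes the proof. ∎

### 3.3. Linearization

**Lemma 3.8 (Derivatives and differences).**

*(i) Let $|\alpha|=k\ge3$ and $g=\partial^\alpha h$. Then the tame estimate*
$$\|\partial^\alpha G\psi-G(\partial^\alpha\psi-Bg)+\operatorname{div}(Vg)\|_{X'}\le C(\|h\|_k+\|\psi\|_k)$$
*holds, with $C$ depending also on $\|\psi\|_{m+2}$.*

*(ii) Let $h_*\in\mathcal H$ and $g=h-h_*$, and let $V,B$ belong to the pair $(h_*,\psi_*)$. Then*
$$\|G\psi-G(h_*)\psi_*-G(\psi-\psi_*-Bg)+\operatorname{div}(Vg)\|_{X'}\le C\|g\|.$$
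*Here $G$ and $X'$ refer to $h$, and $C$ depends also on $\|h_*\|_n$ and $\|\psi_*\|_{m+2}$.*

*Proof.* *Part (i).* Let $(\phi,J,U)$ be the exact triple of $\psi$. By Proposition 3.2 and (3.5), $U$ is bounded in $L^\infty(0,1;H^m)$ and $|\partial_zU|\le Ch$.

Write $\{b,f\}=\partial^\alpha(bf)-b\,\partial^\alpha f-f\,\partial^\alpha b$. The triple $(\partial^\alpha\phi-zgw,\ \partial^\alpha J-zgu,\ \partial^\alpha U)$ has the residuals
$$
\begin{aligned}
e_1&=z\{\nabla h,w\}-zg\nabla w,& e_2&=zg\operatorname{div}u-z\textstyle\sum_i\{\partial_ih,u_i\},\\
e_3&=\{h,w\}-zg\,\partial_zw,& e_4&=\{h,u\}-zg\,\partial_zu.
\end{aligned}
$$
The terms containing $g$ contribute at most $C\|g\|$ to $\mathcal E$.

The bracket $\{\nabla h,U\}$ is a sum of products of derivatives of $\nabla^2h$ and $\nabla U$, of total order $k-2$. By (2.2), its norm is at most $C(\|h\|_k+\|U\|_{k-1})$.

In $\{h,U\}$, the terms with exactly one derivative on $h$ have $Y$-norm at most $C\|U\|_{k-1}$, by (2.1). The other terms are products of derivatives of $\nabla^2h$ and $\nabla U$ of total order $k-3$. By (2.2), their norm $\|\cdot\|_1$ is at most $C(\|h\|_k+\|U\|_{k-1})$.

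The tame estimate of Proposition 3.2 gives $\|U\|_{k-1}\le C(\|\psi\|_k+\|h\|_k)$. Now apply Lemma 3.5(iii).

*Part (ii).* Let $(\phi,J,U)$ be the exact triple of $(h_*,\psi_*)$. Relative to $h$, the triple $(\phi+zgw,\ J+zgu,\ U)$ has the residuals
$$e_1=zg\nabla w,\qquad e_2=-zg\operatorname{div}u,\qquad e_3=zg\,\partial_zw,\qquad e_4=zg\,\partial_zu.$$
By (3.5), $g\,\partial_zU=(hg-g^2)\,\mathcal B(z\nabla h_*)\nabla U$. Since $\|g^2\|_1\le C\|g\|$, we obtain $\mathcal E\le C\|g\|$. Lemma 3.5(iii) gives the claim. ∎

## 4. The Muskat operator

A subscript $-$ or $+$ indicates that an object of Section 3 is formed with $h$ or with $1-h$, respectively. If $\mu_+=0$, all terms and equations referring to the upper layer are omitted.

### 4.1. The transmission problem

**Lemma 4.1 (Uniform invertibility).** *Let $\mu_+>0$. Then $A=\mu_+G_-+\mu_-G_+$ is bijective on the smooth functions of mean zero, and $\|A^{-1}f\|_s\le C\|f\|_{s-1}$ for all $s\in\mathbb R$.*

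*Proof.* For $\psi$ of mean zero, Lemma 3.5(ii) gives $\|\psi\|_{1/2}\le C\|A\psi\|_{-1/2}$. For $s>1/2$, apply this to $\Lambda^{s-1/2}\psi$ and use (3.8) to obtain
$$\|\psi\|_s\le C\big(\|A\psi\|_{s-1}+\|\psi\|_{s-1/2}\big).$$
Interpolation and the case $s=1/2$ remove the last term.

Surjectivity is classical for $0<h<1$. It extends to $\mathcal H$ by these uniform bounds and (3.6). The case $s<1/2$ follows by duality, since $A$ is symmetric. ∎

Set $\Theta_+f=-A^{-1}G_-f$ and $\Theta_-f=(f+\mu_+\Theta_+f)/\mu_-$. These operators are bounded on every $H^s$, and
$$\mu_-\Theta_-f-\mu_+\Theta_+f=f,\qquad G_-\Theta_-f+G_+\Theta_+f=0. \tag{4.1}$$
With $\psi_\pm=\Theta_\pm h$, formulas (1.1) and (1.2) now define $\mathcal N(h)$ and $a(h)$ for all $h\in\mathcal H$. Definition 3.4 and (3.7) give
$$\mathcal N(h)=\operatorname{div}(h\bar u_-)=-\operatorname{div}((1-h)\bar u_+),\qquad a(h)=1-\mu_-B_--\mu_+B_+ . \tag{4.2}$$
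Combining Lemmas 3.6 and 4.1 with (3.6) and the identity $A_1^{-1}-A_2^{-1}=A_1^{-1}(A_2-A_1)A_2^{-1}$, we obtain for $s\ge m$ that
$$\|\mathcal N(h)\|_s\le C\|h\|_{s+1},\qquad \|\mathcal N(h_1)-\mathcal N(h_2)\|_s+\|a(h_1)-a(h_2)\|_s\le C\|h_1-h_2\|_{s+2}. \tag{4.3}$$

**Remark 4.2.** Where a layer has zero thickness, its fields $\phi$ and $U$ do not depend on $z$. They therefore define a potential and a velocity that are continuous on the closed layer, and these solve Darcy's law classically. Where $h=0$, both $\nabla h$ and $\mathcal N(h)$ vanish. So the upper fluid satisfies the no-flow condition on the exposed part of the bottom. For $\mu_+>0$, the same holds for the lower fluid on the top.

Condition (1.2) clearly holds if $\mu_-=\mu_+$, and by (4.3) it holds for small $h$. It also holds for one phase.

**Lemma 4.3 (Rayleigh–Taylor condition for one phase).** *If $\mu_+=0$, then $a(h)\ge1/C$.*

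*Proof.* By continuity we may assume $h>0$. The pressure $p$ is harmonic in $\Omega_-$, vanishes on the interface, and satisfies $\partial_yp=-1$ on the bottom. Thus $p\ge0$, and $a=-\partial_yp|_{y=h}$. By (3.5) we have $|\partial_y^2p|\le C$. So there is $\delta\ge1/C$ with $-\partial_yp\ge1/2$ for $y\le2\delta$.

If $h(x)\le2\delta$, then $a(x)\ge1/2$. Otherwise $p(x,\delta)\ge\delta/2$, and $\Omega_-$ contains a ball of radius $1/C$ touching the interface at $(x,h(x))$. Since $h$ is Lipschitz, its center is joined to $(x,\delta)$ by a Harnack chain of length at most $C$. Harnack's inequality and Hopf's lemma give $a(x)\ge1/C$. ∎

### 4.2. Energy inequalities

The two fluids slide along each other at the interface. This produces a term of the same order as the dissipation, which we control with the results of Section 3.2.

**Lemma 4.4 (Linear energy inequality).** *Let $a>0$, $V_\pm$, $g$, $F$, $\Phi_\pm$ and $r_\pm$ be smooth, and suppose that*
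$$
\begin{aligned}
-F&=G_-\Phi_--\operatorname{div}(V_-g)+r_-,\\
F&=G_+\Phi_++\operatorname{div}(V_+g)+r_+,\\
ag&=\mu_-\Phi_--\mu_+\Phi_+ .
\end{aligned}\tag{4.4}
$$
*Then*
$$\langle ag,F\rangle\le C\big(\|g\|^2+\|r_-\|_{X_-'}^2+\|r_+\|_{X_+'}^2\big).$$
*The constant depends also on $\min a$ and on finitely many derivatives of $a$ and $V_\pm$.*

*Proof.* Put $\Psi_\pm=\Theta_\pm(ag)$, so that $\|\Psi_\pm\|\le C\|g\|$. Let
$$I=\mu_-|\Psi_-|_h^2+\mu_+|\Psi_+|_{1-h}^2.$$
By (4.1) and the symmetry of $G_\pm$,
$$\mu_-\langle G_-\Phi_-,\Psi_-\rangle+\mu_+\langle G_+\Phi_+,\Psi_+\rangle=\langle ag,G_-\Psi_-\rangle=I.$$
Testing the first two equations of (4.4) with $\mu_-\Psi_-$ and $\mu_+\Psi_+$ therefore gives
$$\langle ag,F\rangle=-I+\mu_-\langle\Psi_-,\operatorname{div}(V_-g)\rangle-\mu_+\langle\Psi_+,\operatorname{div}(V_+g)\rangle-\sum_\pm\mu_\pm\langle r_\pm,\Psi_\pm\rangle .$$
Insert $g=(\mu_-\Psi_--\mu_+\Psi_+)/a$ and integrate by parts. Up to an error of at most $C\|g\|^2$, the two middle terms equal
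$$\mu_-\mu_+\langle\Psi_-,W\cdot\nabla\Psi_+\rangle,\qquad W=(V_+-V_-)/a.$$

Using a cut-off function of $h$, split $W=W_1+W_2$, with $W_1$ supported in $\{h\ge1/3\}$ and $W_2$ in $\{1-h\ge1/3\}$. Let $R$ be given by Lemma 3.7 for $W_1$. Up to an error of at most $C\|g\|\|\Psi_-\|_{X_-}$, the term $\langle\Psi_-,W_1\cdot\nabla\Psi_+\rangle$ equals
$$\langle G_-\Psi_-,R\Psi_+\rangle=-\langle G_+\Psi_+,R\Psi_+\rangle.$$
By (3.9) for the upper layer, this is bounded by $C\|g\|\|\Psi_+\|_{X_+}$. For $W_2$, integrate by parts and exchange the roles of the layers. Altogether,
$$\langle ag,F\rangle\le-I+C\big(\|g\|+\|r_-\|_{X_-'}+\|r_+\|_{X_+'}\big)\big(\|g\|+\sqrt I\big),$$
and Young's inequality concludes the proof. ∎

**Proposition 4.5 (Nonlinear energy inequalities).** *Let $h,h_*\in\mathcal H$ and $a_0>0$. The following hold with constants that depend also on $a_0$, and in (ii) on $\|h_*\|_n$.*

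*(i) If $a(h)\ge a_0$ and $|\alpha|=k\ge3$, then one has the tame estimate*
$$\langle a(h)\,\partial^\alpha h,\partial^\alpha\mathcal N(h)\rangle\le C(1+\|h\|_k^2).$$

*(ii) If $a(h_*)\ge a_0$, then*
$$\langle a(h_*)(h-h_*),\mathcal N(h)-\mathcal N(h_*)\rangle\le C\|h-h_*\|^2.$$

*Proof.* *Part (i).* Set $g=\partial^\alpha h$, $F=\partial^\alpha\mathcal N(h)$ and $\Phi_\pm=\partial^\alpha\psi_\pm\pm B_\pm g$. By (4.2) and Lemma 3.8(i), applied to both layers, (4.4) holds with $a=a(h)$ and
$$\|r_\pm\|_{X_\pm'}\le C(1+\|h\|_k+\|\psi_+\|_k).$$
In view of Lemma 4.4, it remains to prove the tame bound $\|\psi_+\|_k\le C(1+\|h\|_k)$ when $\mu_+>0$. From (4.4),
$$A\Phi_+=\big[\mu_-\operatorname{div}((V_--V_+)g)-G_-(ag)\big]-\mu_-(r_-+r_+).$$
The bracket has mean zero, hence so does the last term. Apply Lemma 4.1 with $s=0$ to the bracket and with $s=1/2$ to the last term. It follows that the part of $\partial^\alpha\psi_+$ with frequencies $|\xi|>N$ has norm at most
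$$C\|h\|_k+CN^{-1/2}(1+\|h\|_k+\|\psi_+\|_k).$$
The remaining part has norm at most $N^k\|\psi_+\|\le CN^k$. Summing over $\alpha$ and choosing $N$ large gives the bound.

*Part (ii).* Set $g=h-h_*$, $F=\mathcal N(h)-\mathcal N(h_*)$ and $\Phi_\pm=\psi_\pm(h)-\psi_\pm(h_*)\pm B_\pm g$, where $a$, $V_\pm$ and $B_\pm$ now belong to $h_*$. By Lemma 3.8(ii), (4.4) holds with $\|r_\pm\|_{X'_\pm}\le C\|g\|$. Apply Lemma 4.4. ∎

## 5. Existence theory and finite-time breakdown

A *solution* on a time interval is a $C^1$ map into $C^\infty(\mathbb T)$, with values in $\mathcal H$, that satisfies $\partial_th=\mathcal N(h)$. It is *stable* if $a(h)>0$ throughout.

### 5.1. Local well-posedness

**Theorem 5.1 (Existence and uniqueness).** *Let $d\ge1$, $\mu_->0$ and $\mu_+\ge0$. There is $k_0=k_0(d)$ such that the following holds for every $h_0\in\mathcal H$ with $a(h_0)>0$.*

*(i) There is a stable solution with initial value $h_0$ on a maximal interval $[0,T^*)$. For fixed $L$ and $\mu_\pm$, the time $T^*$ is bounded below in terms of $\|h_0\|_{k_0}$ and $\min a(h_0)$. If $T^*<\infty$, then*
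$$\|h(t)\|_{k_0}+\frac1{\min a(h(t))}\to\infty\qquad\text{as }t\uparrow T^*. \tag{5.1}$$
*For $\mu_+\in\{0,\mu_-\}$, every $h_0\in\mathcal H$ is admissible, and (5.1) means $\|h(t)\|_{k_0}\to\infty$.*

*(ii) Any solution $\tilde h$ on $[0,T]$, with $T<T^*$, satisfies $\|\tilde h(t)-h(t)\|\le C\|\tilde h(0)-h_0\|$. The constant depends on $T$, on $\min a(h)$ and on the $H^{k_0}$ norms of both solutions. In particular, $h$ is unique.*

*(iii) The set $\{h=0\}$ is transported by the smooth field $-\bar u_-$. If $\mu_+=0$, it does not move.*

*Proof.* Choose an integer $k_0\ge m+4$ such that $\|h\|_{k_0}$ controls $\|\bar u_\pm\|_m$ and the constants in Lemma 4.3, in Proposition 4.5, and in (4.3) for $s\le m+2$. This is possible because Proposition 4.5(i) is tame.

*Part (i).* For small $\varepsilon>0$, consider
$$\partial_th=\mathcal N(h)+\varepsilon\Delta h,\qquad h|_{t=0}=\varepsilon+(1-2\varepsilon)h_0.$$
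Let $r>2$ be a non-integer. By Schauder theory for the straightened elliptic problem, $\mathcal N:C^r\to C^{r-1}$ is Lipschitz on bounded sets of interfaces that stay a fixed distance from the walls. Duhamel's formula and parabolic smoothing thus give a smooth solution. It continues as long as $\|h\|_{k_0}$ is bounded and $h$ stays away from $0$ and $1$.

Let $a_0=\min a(h_0)$, and consider a time interval on which
$$\|h\|_{k_0}\le b,\qquad |a(h)-a(h_0)|\le a_0/2, \tag{5.2}$$
with $b$ to be chosen. By (4.2) and the maximum principle, $h\ge\varepsilon e^{-Ct}$. If $\mu_+>0$, the same bound holds for $1-h$. If $\mu_+=0$, then $\max h$ does not increase. Indeed, the harmonic extension of $h$ is largest at the highest point of the interface, so $\mathcal N(h)\le0$ there. Thus the walls are not reached while (5.2) holds.

Next, $\|\partial_th\|_{m+2}\le C$, so (4.3) gives $|\partial_ta(h)|\le C$. For $k\ge k_0$, put
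$$E_k=1+\sum_{|\alpha|=k}\int_{\mathbb T}a(h)\,|\partial^\alpha h|^2\,dx.$$
Since $0\le h\le1$, this is comparable to $1+\|h\|_k^2$, with constants independent of $b$. Proposition 4.5(i) and the inequality $2\langle ag,\Delta g\rangle\le\langle\Delta a,g^2\rangle$ yield
$$\frac{d}{dt}E_k\le C_kE_k,$$
where $C_k$ depends on $b$ and $a_0$, but not on $\varepsilon$.

Choose $b$ so large that $E_{k_0}\le2E_{k_0}(0)$ implies $\|h\|_{k_0}\le b/2$. A continuity argument shows that (5.2) persists up to a time $T>0$ that depends only on $\|h_0\|_{k_0}$ and $a_0$. On $[0,T]$, all $E_k$ are bounded uniformly in $\varepsilon$. By compactness and (4.3), a subsequence converges to a stable solution.

The lower bound on $T$, together with (ii), gives the maximal solution and (5.1). The last assertion follows from (1.2) and Lemma 4.3.

*Part (ii).* Apply Proposition 4.5(ii), the bound $|\partial_ta(h)|\le C$ and Gronwall's lemma to $\int a(h)(\tilde h-h)^2\,dx$.

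*Part (iii).* The first claim follows from $\partial_th=\operatorname{div}(h\bar u_-)$. If $\mu_+=0$, then $\bar u_-=\nabla h/\mu_-=0$ on $\{h=0\}$. ∎

### 5.2. A monotonicity formula at contact points

Let $\Pi$ be the Poisson kernel of the slab with pole at the origin,
$$\Pi(x,y)=L^{-d}\sum_\xi\frac{\sinh((1-y)|\xi|)}{\sinh|\xi|}\,e^{ix\cdot\xi},\qquad 0<y<2,$$
where the coefficient at $\xi=0$ is $1-y$. It is harmonic, positive for $0<y<1$ and zero for $y=1$. It is an approximate identity as $y\downarrow0$.

Near the origin, $\Pi$ differs from the Poisson kernel of the half-space by a smooth function. Away from the origin, it is smooth up to $y=0$ and vanishes there. Writing $|x|$ for the distance to $0$ in $\mathbb T$, we thus have
$$|\partial_y^i\Pi(x,y)|\le c_i|x|^{-d-i}\quad(0\le y\le\tfrac32),\qquad \Pi(x,0)=\partial_y^2\Pi(x,0)=0\quad(x\ne0). \tag{5.3}$$

For $h\in\mathcal H$ with $h(0)=0$, define
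$$\mathcal M(h)=\int_{\mathbb T}\Pi(x,h(x))\,dx,\qquad \mathcal D(h)=\int_{\mathbb T}\big(\partial_y\Pi(x,0)-\partial_y\Pi(x,h(x))\big)\,dx.$$
Since $h\le C|x|^2$, both integrands are $O(|x|^{1-d})$ by (5.3). Moreover, $\mathcal M(h)>0$ unless $h\equiv0$.

**Lemma 5.2.** *One has $\mathcal D(h)\ge\frac32\mathcal M(h)^2$.*

*Proof.* Let $\Gamma_l>0$ be the fundamental solution of $\pi^2l^2-\Delta$ on $\mathbb T$. It has integral $(\pi l)^{-2}$, and for $x\ne0$ it decays exponentially in $l$. Expanding $\Pi$ in a sine series in $y$ gives, for $x\ne0$,
$$\Pi(x,y)=2\sum_{l\ge1}\pi l\sin(\pi ly)\,\Gamma_l(x).$$
Consequently,
$$\partial_y\Pi(x,0)-\partial_y\Pi(x,y)=2\sum_{l\ge1}\pi^2l^2(1-\cos\pi ly)\,\Gamma_l(x).$$
Apply the Cauchy–Schwarz inequality in $(l,x)$ and use $\sin^2\le2(1-\cos)$. This gives
$$\mathcal M^2\le\Big(4\sum_{l\ge1}(\pi l)^{-2}\Big)\mathcal D=\tfrac23\mathcal D.\qquad∎$$

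**Proposition 5.3 (Monotonicity formula).** *Let $h$ be a solution with $h(0,t)=0$ and $\bar u_-(0,t)=0$ for all $t$. Put $K(t)=\nabla^2h(0,t)$.*

*(i) If $\mu_+=0$, then $\mu_-\frac{d}{dt}\mathcal M=\mathcal D$.*

*(ii) If $K(0)$ is positive definite, then so is $K(t)$, and*
$$\frac{d}{dt}\Big(\frac{\mu_-}{d+2}\log\det K+(\mu_--\mu_+)\mathcal M\Big)=\operatorname{tr}K+\mathcal D.$$

*Proof.* *Step 1: An identity for harmonic test functions.* Let $q_\pm=\mu_\pm\phi_\pm|_0$ be the pressures on the two walls. Let $\zeta$ be harmonic near the closed slab, and write $\partial_\nu\zeta=(\partial_y\zeta-\nabla h\cdot\nabla\zeta)|_{y=h}$.

Suppose first that $0<h<1$. Apply Green's second identity in each layer, multiply by $\mu_\pm$, and add. By (1.1), this gives
$$\int_{\mathbb T}q_-\partial_y\zeta(x,0)-q_+\partial_y\zeta(x,1)\,dx=\int_{\mathbb T}(\mu_--\mu_+)\mathcal N(h)\,\zeta(x,h)+h\,\partial_\nu\zeta\,dx.$$
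Since $\int_{\mathbb T}h\,\partial_\nu\zeta\,dx=\int_{\Omega_-}\partial_y\zeta$, we arrive at
$$\int_{\mathbb T}q_-\partial_y\zeta(x,0)-q_+\partial_y\zeta(x,1)\,dx=\int_{\mathbb T}(\mu_--\mu_+)\mathcal N(h)\,\zeta(x,h)+\zeta(x,h)-\zeta(x,0)\,dx. \tag{5.4}$$
By (3.6) and Lemma 4.1, all terms depend continuously on $h$. So (5.4) holds for every $h\in\mathcal H$.

*Step 2: The pressure at the contact point.* Take $\zeta=\partial_y\Pi(x,y+\varepsilon)$, so that $\partial_y\zeta=-\Delta\Pi(x,y+\varepsilon)$, and let $\varepsilon\downarrow0$. The left-hand side of (5.4) tends to $-\Delta q_-(0)$. In the same way, $\int h\,\partial_y\zeta(x,0)\,dx\to-\operatorname{tr}K$.

By (5.3),
$$|\zeta(x,h)-\zeta(x,0)-h\,\partial_y\zeta(x,0)|\le Ch^2|x|^{-d-3}\le C|x|^{1-d}.$$
By dominated convergence, the integral of the expression inside the absolute value tends to $-\mathcal D$.

The hypotheses and (4.2) give $|\mathcal N(h)|\le C|x|^2$, locally uniformly in time. Hence $|\mathcal N(h)\zeta(x,h)|\le C|x|^{1-d}$, and
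$$\int_{\mathbb T}\mathcal N(h)\,\zeta(x,h)\,dx\to\int_{\mathbb T}\partial_th\,\partial_y\Pi(x,h)\,dx=\frac{d}{dt}\mathcal M.$$
The same bound justifies differentiating $\mathcal M$ under the integral. We conclude that
$$\Delta q_-(0)+(\mu_--\mu_+)\frac{d}{dt}\mathcal M=\operatorname{tr}K+\mathcal D. \tag{5.5}$$

*Step 3: Proof of (i).* By (3.5), $|w_-|\le Ch$. If $\mu_+=0$, it follows that $q_-=h+\mu_-h\,\theta_-|_0=h+O(|x|^4)$. Thus $\Delta q_-(0)=\operatorname{tr}K$, and (5.5) gives (i).

*Step 4: Proof of (ii).* Again by (3.5),
$$\bar u_-=u_-|_0+O(h)=\mu_-^{-1}\nabla q_-+O(|x|^2).$$
Hence $\bar u_-=\Sigma x+O(|x|^2)$, where $\Sigma=\mu_-^{-1}\nabla^2q_-(0)$ is symmetric. Comparing the quadratic terms in $\partial_th=\operatorname{div}(h\bar u_-)$ yields
$$\frac{d}{dt}K=K\Sigma+\Sigma K+(\operatorname{tr}\Sigma)K.$$
This linear equation preserves positive definiteness, and it implies
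$$\frac{d}{dt}\log\det K=(d+2)\operatorname{tr}\Sigma=\frac{d+2}{\mu_-}\,\Delta q_-(0).$$
Inserting this into (5.5) gives (ii). ∎

### 5.3. Finite-time breakdown

**Theorem 5.4 (Finite lifespan).** *Let $d\ge1$, and let $h_0\in\mathcal H$ satisfy $h_0(0)=0$.*

*(i) If $\mu_+=0$ and $h_0\not\equiv0$, then*
$$T^*\le\frac{2\mu_-}{3\,\mathcal M(h_0)}<\infty,\qquad\text{and}\qquad \|h(t)\|_{k_0}\to\infty\ \text{ as }t\uparrow T^*.$$

*(ii) Let $\mu_+\ge0$ be arbitrary. Suppose that $h_0(-x)=h_0(x)$, that $\nabla^2h_0(0)$ is positive definite, and that $a(h_0)>0$. Put*
$$\gamma=\frac{(d+2)(\mu_--\mu_+)}{d\,\mu_-},\qquad Z_0=\big(\det\nabla^2h_0(0)\big)^{1/d}e^{\gamma\mathcal M(h_0)}.$$
*Then $T^*\le c\,(1+1/Z_0)$ with $c=c(d,\mu_-,\mu_+)$. In particular, (5.1) occurs.*

*Proof.* *Part (i).* By Theorem 5.1(iii) and its proof, Proposition 5.3 applies. Together with Lemma 5.2, it gives $\mu_-\frac{d}{dt}\mathcal M\ge\frac32\mathcal M^2$. Since $\mathcal M$ is finite on $[0,T^*)$, the bound on $T^*$ follows. The norm blows up by Theorem 5.1(i).

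*Part (ii).* By uniqueness, $h$ stays even, so $\bar u_-$ is odd. Hence $\bar u_-(0,t)=0$, and $h(0,t)=0$ by Theorem 5.1(iii).

Let $Z=(\det K)^{1/d}e^{\gamma\mathcal M}$. We combine Proposition 5.3(ii), Lemma 5.2 and the inequality $\operatorname{tr}K\ge d(\det K)^{1/d}$ to get
$$\frac{d}{dt}\log Z=\frac{d+2}{d\,\mu_-}\,(\operatorname{tr}K+\mathcal D)\ge\frac1{\mu_-}\big(Ze^{-\gamma\mathcal M}+\mathcal M^2\big).$$
Recall that $\mathcal M\ge0$, and let $\gamma_1=\max\{1,|\gamma|\}$. If $Z\le e$, we distinguish whether $\mathcal M\le1$ or not. If $Z\ge e$, we distinguish whether $2\gamma_1\mathcal M\le\log Z$ or not. This gives a constant $c'=c'(d,\mu_-,\mu_+)>0$ with
$$\frac{d}{dt}\log Z\ge c'Z\quad\text{if }Z\le e,\qquad \frac{d}{dt}\log Z\ge c'(\log Z)^2\quad\text{if }Z\ge e.$$
Thus $Z$ can stay below $e$ for a time of at most $1/(c'Z_0)$. After that, it can stay finite for a time of at most $1/c'$. Since $Z$ is finite on $[0,T^*)$, the claim follows. ∎

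Stability was used in (ii) only to preserve the symmetry. So no even solution with this initial value, stable or not, exists beyond the stated time.

**Example 5.5.** Let $h_0=\varepsilon\sum_{i=1}^d\big(1-\cos(2\pi x_i/L)\big)$. For any viscosities and all small $\varepsilon>0$, we have $h_0\in\mathcal H$, and $a(h_0)>0$ by (4.3). Moreover, $\mathcal M(h_0)=O(\varepsilon)$, so $Z_0$ is comparable to $\varepsilon$. Hence, in every dimension and for every viscosity ratio, these arbitrarily small analytic data generate unique stable solutions with $0<T^*\le C/\varepsilon$.
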